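\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\psc}{\mathcal{R}^{+}}
\newcommand{\tg}{\tilde g}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\begin{document}

\subjclass[2020]{Primary: 57S05, 57S17, 57K41. Secondary: 57R10, 53C21.}

\title[Finite symmetries of $S^4$ and Morlet's theorem]{Finite symmetries of $S^4$ and the failure of Morlet's theorem in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

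\begin{abstract}
A smooth pseudofree action of $\ZZ_4$ on the standard $S^4$ is constructed which is linear both topologically and from the point of view of tangent bundles, but whose generator is not smoothly isotopic to the identity. It follows that Morlet's theorem is false in dimension four. The map $B\Diff_\partial(D^4)\to\Omega^4(\Top(4)/\OO(4))$ is not injective on fundamental groups, and its homotopy fiber has infinitely many nonzero homotopy groups. The same action shows that the space of positive scalar curvature metrics on $S^4$ has infinitely many nonzero homotopy groups.
\end{abstract}

\maketitle

Nonlinear actions of finite groups can be used to probe the diffeomorphism group of a sphere. As Chen, Kwasik and Schultz recall in \cite{CKS}, this is how C.~B.~Thomas showed that $\OO(6)\subset\Diff(S^5)$ is not a homotopy equivalence. They had the same goal in view for $S^4$, and they pointed to gauge theory as a tool for studying its exotic symmetries. Their target was the four-dimensional Smale Conjecture, which amounts to the contractibility of the group $\Diff_\partial(D^4)$ of diffeomorphisms of the disk that are the identity near the boundary.

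That conjecture is false. Watanabe \cite{Wa} found rationally nontrivial classes in higher homotopy groups. Lin and Mukherjee \cite{LM} identified a possible $\ZZ_2$-valued gauge theoretic invariant of diffeomorphisms of $S^4$. Kang, Park and Taniguchi \cite{KPT} have recently used it to study exotic diffeomorphisms of $S^4$ and its metrics of positive scalar curvature.

In high dimensions the Smale Conjecture fails too, but there it has an exact replacement. Morlet's theorem ({\it cf.} \cite{BL}, \cite[Essay V]{KS}) says that for $n\neq4$ the derivative induces a weak equivalence
$$\mu\colon B\Diff_\partial(D^n)\longrightarrow\Omega^n_0\bigl(\Top(n)/\OO(n)\bigr).$$
Thus a family of smooth disks is determined by bundle theory. The map $\mu$ is also defined for $n=4$, and then the whole loop space is connected. This leaves the following question, which as far as we know has remained open.

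\vspace{2mm}
\noindent{\bf Question.} {\it Does Morlet's theorem hold for the standard $4$-disk?}
\vspace{2mm}

Watanabe's classes are no obstacle, since Lin and Xie \cite{LX} showed that the invariants detecting them depend only on bundle data. Our main result is that the answer is no.

\begin{thm}\label{thm:morlet}
The map $\mu\colon B\Diff_\partial(D^4)\to\Omega^4(\Top(4)/\OO(4))$ is not a weak equivalence. More precisely:
\begin{itemize}
\item[(a)] the homomorphism $\pi_0\Diff_\partial(D^4)\to\pi_5(\Top(4)/\OO(4))$ is not injective;
\item[(b)] the homotopy fiber of $\mu$ has nonzero homotopy groups in infinitely many degrees.
\end{itemize}
\end{thm}

The method also applies to the space $\psc(S^n)$ of metrics of positive scalar curvature. This space is contractible for $n=3$ \cite{BK}, and has infinitely many nonzero homotopy groups for $n\geq6$ \cite{BERW}. Watanabe's bundles give no information about it, because they carry fiberwise metrics of positive scalar curvature \cite{BW}.

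\begin{thm}\label{thm:psc}
The component of the round metric in $\psc(S^4)$ has nonzero homotopy groups in infinitely many degrees.
\end{thm}

Both theorems come from a single finite symmetry. Call a homeomorphism of smooth manifolds {\it formally smooth} if it is equipped with a homotopy between the two resulting vector bundle structures on the topological tangent bundle.

\begin{thm}\label{thm:action}
There is a smooth action of $\ZZ_4$ on the standard $S^4$, free away from two fixed points, such that
\begin{itemize}
\item[(a)] it is conjugate to a linear action by an equivariantly formally smooth homeomorphism;
\item[(b)] its generator is not smoothly isotopic to the identity.
\end{itemize}
\end{thm}

We claim no priority for the disconnectedness of $\Diff_\partial(D^4)$ or of $\psc(S^4)$, for which see \cite{KPT}; that paper is not used below. The new points are that an exotic diffeomorphism can be invisible to smoothing theory, and that gauge theory detects families in arbitrarily high degrees. The one gauge theoretic computation we import is due to Miyazawa \cite{Mi}, whose homotopy spheres with involutions are the model for our construction. We recognize the standard sphere with the twins of Montesinos \cite{Mo} and Plotnick \cite{Pl}. For related standardness results see \cite{NS} and \cite{HKM}.

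Our arguments do not identify the degrees in Theorems \ref{thm:morlet}(b) and \ref{thm:psc}, although they give one in every interval $[k,8k+17]$ with $k\geq1$. They are also $2$-primary, so the following remain.

\vspace{2mm}
\noindent{\bf Problem 1.} {\it Is $\mu$ an equivalence after inverting $2$, or at least rationally?}

\vspace{2mm}
\noindent{\bf Problem 2.} {\it Does $\psc(S^4)$ have an infinite homotopy group?}
\vspace{2mm}

There are three parts. Section 1 constructs the action and proves Theorem \ref{thm:action}(a). Section 2 proves Theorems \ref{thm:action}(b) and \ref{thm:morlet}(a). Section 3 proves Theorems \ref{thm:morlet}(b) and \ref{thm:psc}.

\section{A pseudofree action on $S^4$: standardness and formal linearity}

\noindent{\it Construction of the action.}
Let $Y$ be the Brieskorn homology sphere $\Sigma(2,3,7)$ and let $\tau$ be complex conjugation on $Y$. This is the covering involution of $Y$ as the double cover of $S^3$ branched along the $(-2,3,7)$-pretzel knot. It induces a reflection of the base orbifold $S^2(2,3,7)$.

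Let $\Gamma$ be the $(2,3,7)$ reflection group and $\Gamma^+$ its rotation subgroup. Then $\Gamma^+$ is $\pi_1(Y)$ modulo its center, and the group $\Pi$ of lifts of $1$ and $\tau$ to the universal cover of $Y$ maps onto $\Gamma$. We regard $\Gamma$ as the quotient of $\mathrm{PGL}_2(\ZZ)$ by the normal closure of $\left(\begin{smallmatrix}1&7\\0&1\end{smallmatrix}\right)$, and we put
$$G=\begin{pmatrix}-1&-1\\1&2\end{pmatrix},\qquad\text{so that}\qquad G^2=\begin{pmatrix}0&-1\\1&3\end{pmatrix}.$$
Choose $\delta\in\Pi$ over $G$. Since $\det G=-1$, the element $\delta$ covers $\tau$. Put $\gamma=\delta^2\in\pi_1(Y)$. Every automorphism of $\Gamma^+$ is conjugation by an element of $\Gamma$, and $G\notin\Gamma^+$ commutes with $G^2$. Hence the conjugacy class of $G^2$ in $\Gamma^+$ is preserved by all automorphisms.

Let $\ZZ_4=\langle g\rangle$ act freely on $Z=(\RR/4\ZZ)\times Y$ by
$$g(t,y)=(t+1,\tau y).$$
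The quotient is the mapping torus of $\tau$, and its fundamental group is a subgroup of $\ZZ\times\Pi$. Take an embedded loop in $Z/g$ representing $(1,\delta)$. Its preimage $\ell\subset Z$ is an invariant loop in the class $s\gamma^2$, where $s$ is the class of the circle factor.

Give $Z$ the spin structure to which rotation of the circle factor lifts as a circle action. Since $\tau$ has a fixed circle, its lifts to spinors have square $-1$. Therefore $g$ has a lift $\tg$ with $\tg^4=1$.

A framing pulled back from $Z/g$ identifies a neighborhood of $\ell$ with $S^1\times D^3$ so that $g(z,v)=(iz,v)$. The spin structure does not extend over the surgery with this framing, since otherwise $\tg^4$ would be $-1$. So we change the framing by one twist. Now $g(z,v)=(iz,rv)$, where $r$ is a rotation through $\pi/2$, and the spin structure does extend. Put
$$Z_0=Z-\mathrm{int}(S^1\times D^3),\qquad X=Z_0\cup(D^2\times S^2),$$
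and extend $g$ by the same formula. The action on $X$ is free away from two fixed points. It should be compared with the linear action $g_0=(i,r)$ on
$$S^4=(S^1\times D^3)\cup(D^2\times S^2)\subset\CC\times\RR^3.$$

\begin{prop}\label{prop:standard}
The manifold $X$ is diffeomorphic to $S^4$.
\end{prop}

The idea is to choose a different circle action on $Z$, one which is incompatible with $g$. It is supplied by the next lemma. The manifold there is a filling of the three-chain link, whose exceptional fillings were classified in \cite{MP}. We check what is needed directly, using geometrization.

\begin{lemma}\label{lem:E}
There is a compact orientable $3$-manifold $E$ with torus boundary, and a basis $x,\lambda$ of $\pi_1(\partial E)$, with the following properties.
\begin{itemize}
\item[(i)] $H_1(E)=\ZZ$, and $x,\lambda$ map to $12,-5$.
\item[(ii)] The filling $E(\lambda)$ is Seifert fibered over $S^2(2,3,7)$, and $x$ maps to a conjugate of $G^2$ in $\Gamma^+$.
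\item[(iii)] The filling $E(\lambda-2x)$ is a lens space.
\end{itemize}
\end{lemma}

\begin{proof}
The group of the $(2,2,2)$-pretzel link is generated by meridians $x,y,z$ of its three components. The longitudes are
$$\lambda=yx^{-1}zx,\qquad\lambda_y=zy^{-1}xy,\qquad\lambda_z=xz^{-1}yz,$$
and the relations say that each meridian commutes with its longitude. Let $E$ be obtained from the link exterior by filling two boundary tori so as to kill $y^2\lambda_y$ and $z^{-5}\lambda_z^2$. The abelianized relations are $x+2y+z=0$ and $2x+2y-5z=0$. Thus $H_1(E)=\ZZ$ with $(x,y,z)=(12,-7,2)$, and (i) follows.

For (ii), first fill only $\lambda$ and $y^2\lambda_y$. Put $\sigma_1=y$ and $\sigma_2=z^{-1}$. The first filling gives $\sigma_2=x\sigma_1x^{-1}$, and the second gives $x=\sigma_1\sigma_2\sigma_1^{-3}$. Together these are the braid relation. With $\Delta=\sigma_1\sigma_2\sigma_1$ we have
$$x=\Delta\sigma_1^{-4},\qquad\lambda_z=\Delta^2z^6.$$
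The group is therefore the braid group $B_3$, so the manifold is Seifert fibered over $D^2(2,3)$ with fiber $\Delta^2=\lambda_zz^{-6}$. The slope $z^{-5}\lambda_z^2$ meets this fiber $7$ times. Hence $E(\lambda)$ has base $S^2(2,3,7)$ and orbifold group $B_3/\langle\langle\Delta^2,\sigma_1^7\rangle\rangle$. Identify the latter with $\Gamma^+$ by $\sigma_1\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\sigma_2\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$. Then $x=\Delta\sigma_1^3=G^2$.

For (iii), put $w=xy^{-1}$. Killing $\lambda x^{-2}$ gives $z=w^2y$ and $\lambda_y=w^3y^2$. So $w^3$ is central, and $\lambda_z=w^{-3}z^2$. The other two fillings become $w^3y^4=1$ and $z=w^{-6}$. Thus $y=w^{-8}$, and the group is cyclic of order $29$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:standard}]
Let $P=S^1\times E$, and let $\zeta$ be the class of the circle factor. In $H_1(\partial P)$ put
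$$a_1=\lambda+\zeta,\qquad a_2=\lambda-2x+6\zeta.$$
Their images $(-5,1)$ and $(-29,6)$ form a basis of $H_1(P)=\ZZ^2$. Let $Z_k$, for $k=1,2$, be obtained by gluing $T^2\times D^2$ to $P$ so as to kill $a_k$. Then $H_1(Z_k)=\ZZ$. The circle action $\zeta$ extends freely to $Z_1$ and $Z_2$, making them principal bundles over $E(\lambda)$ and $E(\lambda-2x)$. Both bundles admit flat connections, since the bases have finite first homology.

Let $T^2$ act on $S^4\subset\CC^2\times\RR$ in the standard way. A Montesinos twin is the complement of an invariant tubular neighborhood of a principal orbit. It is a neighborhood of the two spheres fixed by the coordinate circles. Surgery on either sphere turns it into $T^2\times D^2$, with the other coordinate circle as meridian. Glue a twin to $P$ linearly so that the coordinate circles become $a_1$ and $a_2$, and call the result $X'$. Then $X'$ is obtained both from $Z_1$ by surgery on a loop in the class $a_2$, and from $Z_2$ by surgery on a loop in the class $a_1$.

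Consider $Z_2$ first. It is a flat circle bundle over a lens space, and its holonomy is injective because $H_1(Z_2)$ is torsion free. It is therefore the mapping torus of a rotation of $S^3$, that is, $Z_2\cong S^1\times S^3$. The loop $a_1$ generates the fundamental group, so surgery on it with either framing gives $S^4$. Thus $X'\cong S^4$.

It remains to identify $X'$ with $X$. Lift the Seifert action of $E(\lambda)$ horizontally to $Z_1$. Together with $\zeta$, the lifted flow generates an effective action of a torus $T$ with orbit orbifold $S^2(2,3,7)$. So there is an exact sequence
$$\pi_1(T)\longrightarrow\pi_1(Z_1)\longrightarrow\Gamma^+\longrightarrow1$$
with $\pi_1(T)$ central. Since $\Gamma^+$ is perfect, $\pi_1(T)$ maps onto $H_1(Z_1)=\ZZ$. An invariant closed $1$-form representing a generator of $H^1(Z_1)$ gives an equivariant map $Z_1\to S^1$. Its fiber is a Seifert homology sphere with multiplicities $2,3,7$, and we identify it with $Y$. Every circle $\xi\in\pi_1(T)$ which generates $H_1(Z_1)$ then gives a splitting $Z_1=S^1\times Y$ in which $\xi$ rotates the first factor.

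With its orientation reversed, the surgery loop has the class $a_1-a_2$, which is $x^2\zeta^{-5}$ in $\pi_1(Z_1)$. By Lemma \ref{lem:E}(ii), after a conjugation $x=\gamma\eta$ with $\eta\in\pi_1(T)$. So the loop has the class $\gamma^2\xi$, where $\xi=2\eta-5\zeta$. The loop generates $H_1(Z_1)$, hence so does $\xi$. Using $\xi$ for the splitting, we identify $Z_1$ with $Z$ and the loop with one homotopic to $\ell$. Homotopic loops in a $4$-manifold are isotopic.

Finally we compare framings. For a torus acting on a connected spin manifold, the obstruction to lifting a circle subgroup to the spin structure is a homomorphism $\epsilon$ from the fundamental group of the torus to $\ZZ_2$. Give $Z_1$ the spin structure which extends over $X'$, and apply this to the translations of a collar of $\partial P$. The circles $a_1$ and $a_2$ have fixed spheres in the twin, so $\epsilon(a_1)=\epsilon(a_2)=1$. Hence $\epsilon(\zeta)=\epsilon(2x-5\zeta)=0$. For the action of $T$ we then get $\epsilon(\xi)=\epsilon(\zeta)=0$. This is the spin structure used to define $X$. Thus the framings agree and $X\cong X'$.
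\end{proof}

For a compact smooth $4$-manifold $M$, let $\Lambda(M)$ be the space of vector bundle structures on its tangent microbundle which are standard near $\partial M$. It is a space of sections with fiber $\Top(4)/\OO(4)$. We use the fact that
\begin{equation}\label{eq:five}
\Top(4)/\OO(4)\longrightarrow\Top/\OO\quad\text{is $5$-connected;}
\end{equation}
see \cite[Theorem 8.7A]{FQ} and \cite{GGHKP}. In particular $\pi_k(\Top(4)/\OO(4))=0$ for $k=1,2,4$.

Remove from $D^2\times S^2$ small invariant open balls around the two fixed points. The rest of the linear sphere is $S^3\times[0,1]$ with the product action. Let $C$ be the rest of $X$. By Proposition \ref{prop:standard} and the disk theorem, $C$ is diffeomorphic to $S^3\times[0,1]$ relative to the boundary, though not equivariantly. The next result gives Theorem \ref{thm:action}(a).

\begin{prop}\label{prop:formal}
There is an equivariant homeomorphism $H\colon C\to S^3\times[0,1]$ which is the identity near the boundary, and a path of $g$-invariant elements of $\Lambda(C)$ from the structure of $C$ to the one pulled back by $H$.
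\end{prop}

\begin{proof}
Put $V=C/g$ and $V_0=(S^3\times[0,1])/g_0$. Both $Z_0$ and $Z_0/g$ are homology circles, with first homology carried by the boundary. So the identity of the boundary extends to a map $Z_0/g\to(S^1\times D^3)/g_0\cong S^1\times D^3$. Extend this by the identity to $f\colon V\to V_0$. The lift of $f$ to the $4$-fold covers is a homology equivalence of simply connected manifolds. Hence $f$ is a homotopy equivalence, and it is simple because $\mathrm{Wh}(\ZZ_4)=0$.

Since $f$ is a diffeomorphism over the complement of $S^1\times D^3$, its smooth normal invariant comes from
$$[(S^1\times D^3)/\partial,\,G/O]=\pi_4(G/O)\oplus\pi_3(G/O)=\ZZ.$$
This group is detected by the signature, so the normal invariant vanishes. We have $L_5^s(\ZZ[\ZZ_4])=0$ ({\it cf.} \cite{HT}). Surgery on a five-dimensional normal cobordism therefore gives a {\it smooth} $s$-cobordism from $V$ to $V_0$ relative to the boundary.

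By \cite[Theorem 7.1A]{FQ} this cobordism is topologically a product. We obtain a homeomorphism $V\to V_0$, homotopic to $f$ relative to the boundary. The smooth structure of the cobordism gives a homotopy between the two vector bundle structures on the {\it stable} tangent microbundle of $V$. As $V$ is four-dimensional, \eqref{eq:five} lifts it to a path in $\Lambda(V)$. Now pass to the $4$-fold covers.
\end{proof}

\section{Monopoles and smooth isotopy}

Let $M$ be a closed connected Riemannian spin $4$-manifold with Dirac operator $D$. For an imaginary $1$-form $a$ and a positive spinor $\phi$, put
$$F(a,\phi)=\bigl(d^*a,\ d^+a-q(\phi),\ D\phi+a\cdot\phi\bigr),$$
where $q$ is normalized by $q(\phi)\cdot\phi=|\phi|^2\phi$. The first component takes values in functions of mean zero. On the usual Sobolev completions $F$ is a linear Fredholm operator plus a compact map. It commutes with $\Pin=S^1\cup jS^1$, which acts on spinors through their quaternionic structure and on forms through $\Pin/S^1=\{\pm1\}$. When $b_1(M)=0$, preimages of bounded sets are bounded \cite[Proposition 3.1]{BF}.

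Suppose $g$ is an orientation preserving isometry of order $m=2$ or $4$, with a lift $\tg$ such that $I=j^{-1}\tg$ satisfies $I^m=1$. Vectors fixed by $I$ are called {\it real}. Thus a form is real if $g^*a=-a$, and a spinor is real if $\tg\phi=j\phi$. Assume that $-1$ is not an eigenvalue of $g^*$ on $H^*(M;\RR)$, and that $D$ has index zero on real spinors.

On real configurations $d^*\oplus d^+$ is then invertible and $F$ has bounded zero set. So it has a Leray--Schauder degree, defined up to sign, and we write $d(M)$ for its absolute value. This is independent of the invariant metric. It is also independent of the sign of $\tg$, since a change of sign conjugates $I$ by $i$. For $m=2$ it is Miyazawa's degree; for free involutions the equations are those of Nakamura \cite{Na}. We need the following case of the computations in \cite[Section 4]{Mi}.

\vspace{2mm}
\noindent{\bf Miyazawa's Theorem.} {\it Let $W$ be the double cover of $S^4$ branched along the $2$-twist spin of the $(-2,3,7)$-pretzel knot, with its covering involution. Then $d(W)=3$.}
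\vspace{2mm}

Let $X_n$ be the $\ZZ_4$-manifold obtained by stacking $n$ copies of $C$ and capping the two ends with linear disks. It is diffeomorphic to $S^4$, and $X_1=X$.

\begin{prop}\label{prop:degree}
The $\ZZ_4$-equivariant index of the Dirac operator of $X_n$ is zero, and $d(X_n)=3^n$.
\end{prop}

This rests on a product formula. For involutions such formulas are in \cite{Mi}, and invariance under surgery on a loop is in \cite{MPT}. We include a proof which also covers order four. The idea of cutting off the nonlinear terms along a neck is Bauer's \cite{Ba}.

Fix a closed connected spin $3$-manifold $N$ with positive scalar curvature and with a symmetry $\tg$ as above, such that $-1$ is not an eigenvalue on $H^*(N;\RR)$. A {\it piece} is a compact connected spin $4$-manifold $M_\alpha$ with boundary $\pm N$, over which the symmetry extends and whose invariant metric is a product near the boundary. We require that $-1$ is not an eigenvalue on $H^*(M_\alpha;\RR)$. We also require that $D$ has index zero on real $L^2$ spinors over the manifold $\widehat M_\alpha$ obtained by attaching a cylindrical end.

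\begin{lemma}\label{lem:product}
Given finitely many pieces, there are integers $d_\alpha\geq0$ such that $d(M_\alpha\cup_NM_\beta)=d_\alpha d_\beta$ whenever the boundaries are opposite. If $M_\alpha$ has positive scalar curvature, then $d_\alpha=1$.
\end{lemma}

\begin{proof}
All sections in this proof are real. Let $M(T)$ be $M_\alpha\cup M_\beta$ with a neck of length $2T$ inserted. Let $\GG\omega$ be the solution of $d^*a=0$, $d^+a=\omega$. Eliminating $a$, we see that the zeros of $F$ are the fixed points of the compact map
$$\Psi(\phi)=(D+A)^{-1}\bigl(A\phi-\GG(q(\phi))\cdot\phi\bigr)$$
of the space of continuous spinors. Here $A$ is any smoothing operator for which $D+A$ is invertible. By the homotopy, product and commutativity properties of the fixed point index \cite{GD}, $d(M(T))$ is the absolute value of the index of $\Psi$ on a large ball.

{\it Linear estimates.} On the neck, both $d^*\oplus d^+$ and $D$ have the form $\partial_t+B$ with $B$ self-adjoint and invertible. This holds because $N$ has no real harmonic forms and has positive scalar curvature. So both operators are Fredholm on $\widehat M_\alpha$. The kernel and cokernel of the first consist of $L^2$ harmonic forms, which inject into cohomology \cite[Proposition 4.9]{APS}. Hence it is invertible. Since $D$ has index zero, unique continuation gives a finite rank operator $A_\alpha$, with smooth kernel supported in $M_\alpha\times M_\alpha$, such that $D+A_\alpha$ is invertible. For a piece of positive scalar curvature take $A_\alpha=0$. Put $A=A_\alpha+A_\beta$.

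For large $T$, splicing the inverses on $\widehat M_\alpha$ and $\widehat M_\beta$ gives the inverses on $M(T)$ up to an error $O(1/T)$ in $L^2$ operator norm ({\it cf.} \cite[Section 3.3]{Do}). Fix a compact set $K\subset\widehat M_\alpha\sqcup\widehat M_\beta$ containing the pieces, and consider sections supported in $K$. By interior elliptic estimates, the inverses on $M(T)$ are bounded in the supremum norm, uniformly in $T$. After restriction to $K$ they converge, in the corresponding operator norm, to the inverses on $\widehat M_\alpha\sqcup\widehat M_\beta$.

{\it Cutting off.} Let $\kappa$ be the scalar curvature, and choose $R\geq1$ with $R^2\geq-\kappa/4$ on all pieces. Let $\rho$ be an invariant cutoff function equal to $1$ on the pieces and vanishing beyond distance $1$ along the neck. Let $\chi$ be another, equal to $1$ on the support of $\rho$ and falling to $0$ over a length $L$. Deform $\Psi$ linearly, first replacing $q(\phi)$ by $\rho q(\phi)$, and then $\GG(\rho q(\phi))$ by $\chi\GG(\rho q(\phi))$.

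At each stage a fixed point satisfies $D\phi+b\cdot\phi=0$ with $d^+b=\rho'q(\phi)+\eta$. Here $\rho'\geq0$ equals $1$ on the pieces, and $\eta$ is supported in the neck. In the first deformation $\eta=0$. In the second, if $|\phi|\leq2R$ on the support of $\rho$, then $|\eta|\leq c/L$ with $c$ independent of $T$ and $L$. At a positive maximum of $|\phi|$ the Weitzenb\"ock formula gives
$$\kappa/4+\rho'|\phi|^2\leq c'|\eta|$$
for a universal constant $c'$. Fix $L$ so large that this is impossible on the neck. Then $|\phi|\leq R$ everywhere. So the index on the ball of radius $2R$ does not change.

{\it Passing to the limit.} The deformed map depends only on the restriction of $\phi$ to $K=\mathrm{supp}\,\chi$. By the last estimate and commutativity, its index is that of the induced map on the ball of radius $2R$ in $C^0(K)$. As $T\to\infty$ these maps converge uniformly to a product $\Psi_\alpha\times\Psi_\beta$, where $\Psi_\alpha$ is given by the same formula on $\widehat M_\alpha$. A fixed point of $\Psi_\alpha$ extends to a solution which decays along the end, so the same maximum principle keeps it off the boundary of the ball. Let $d_\alpha$ be the absolute value of the index of $\Psi_\alpha$. The product formula follows. If $\kappa>0$ on $M_\alpha$, scaling $q$ to zero deforms $\Psi_\alpha$ to the zero map without nonzero fixed points, so $d_\alpha=1$.
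\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degree}]
The manifolds $S^1\times D^3$, $D^2\times S^2$ and $D^4$ have rotationally invariant metrics of positive scalar curvature which are products near the boundary, and the first two can be given the same boundary. Their cylindrical extensions have no $L^2$ harmonic spinors. The equivariant Dirac index of $Z$ vanishes, since the action is free and the signature is zero. By additivity of the index, it vanishes for $Z_0$, for $X$, for $X$ with one or both balls removed, and for $X_n$. The symmetry acts trivially on the cohomology of all these manifolds. So Lemma \ref{lem:product} applies, and gives
$$d(X)=d(Z),\qquad d(X_n)=d(X_{n-1})\,d(X).$$

Let $Z'=Z/g^2$, with the spin structure whose spinors are those on $Z$ satisfying $\tg^2\phi=-\phi$. Then $g$ induces an involution of $Z'$ whose lift has square $-1$. The real configurations on $Z$ and on $Z'$ are the same, so $d(Z)=d(Z')$. For the other spin structure on $Z'$ the lift has square $+1$, because the generator of $H_1(Z')$ is twice a generator of $H_1(Z/g)$.

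By Zeeman's theorem \cite{Ze}, surgery on the $2$-twist spin of the pretzel knot gives the mapping torus of $\tau$, which is $Z/g$. Hence $W$ is obtained from $Z'$ by equivariant surgery on an invariant loop. The covering involution of $W$ has lifts of square $-1$, so the spin structures match. Lemma \ref{lem:product} and Miyazawa's Theorem give $d(Z')=d(W)=3$.
\end{proof}

We turn to isotopy. A Fredholm section of index zero of a Hilbert bundle, with compact zero set, has a mod $2$ Euler number $e$. This is the parity of the number of zeros of a small transverse perturbation, and it is invariant under homotopies with compact zero set.

Let $f$ be an orientation preserving diffeomorphism of $S^4$. Choose a fiberwise metric and spin structure on its mapping torus. The noninvertible quaternionic Fredholm operators of index zero have codimension four. So there is a family of finite rank quaternionic operators $A$ over the circle with $D+A$ invertible, and it is unique up to homotopy. Put
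$$F_A(a,\phi)=F(a,\phi)+\bigl(0,\,0,\,\psi(\|(a,\phi)\|)A\phi\bigr),$$
where $\psi$ has compact support and equals $1$ near $0$. The zero set of $F_A$ is compact. In each fiber the origin is an isolated zero, and it is the only zero with $\phi=0$.

The group $\Pin$ acts freely where $\phi\neq0$. On the quotient of this part of the family, $F_A$ defines a Fredholm section of index zero with compact zero set. Let $\beta(f)\in\ZZ_2$ be its Euler number. The two fiberwise spin structures give the same quotient, since $-1\in\Pin$. So $\beta(f)$ depends only on the smooth bundle over the circle, and the round metric shows that $\beta(\mathrm{id})=0$. This is a counting version of the invariant of \cite{LM}.

\begin{prop}\label{prop:beta}
For the generator $g$ of the action on $X\cong S^4$ we have $\beta(g)=1$.
\end{prop}

We use a standard localization principle.

\begin{lemma}\label{lem:local}
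Let an involution act on a Hilbert bundle and preserve a Fredholm section of index zero with compact zero set. Over each component of the fixed set, regard the section as a section of the invariant subbundle, and assume that its index there is at most zero. Then $e$ is the sum of the Euler numbers over the components of index zero.
\end{lemma}

\begin{proof}
Extend a small transverse perturbation from the fixed set, and average it. Now finitely many zeros are fixed, all on components of index zero, and they are nondegenerate along the fixed set. At each of them the derivative has index zero on the $(-1)$-eigenspace. It can be made invertible by a small equivariant perturbation of finite rank which vanishes on the fixed set. The remaining zeros form a compact set on which the involution is free. They can be made transverse in the quotient, and then they occur in pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:beta}]
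Use an invariant metric on $X$. By Proposition \ref{prop:degree}, the kernel and cokernel of $D$ are isomorphic quaternionic representations of $\ZZ_4$. So $A$ can be taken constant and commuting with $\tg$. Let $\BB$ be the space of configurations with $\phi\neq0$, modulo $\Pin$. Then $\beta(g)$ is the Euler number of a section over the mapping torus of $g\colon\BB\to\BB$.

If $[v]\in\BB$ is fixed by $g^k$, then $\tg^kv=uv$ for a unique $u\in\Pin$. The corresponding part of the fixed set is the quotient of $\{v:\tg^kv=uv\}$ by the centralizer of $u$. The derivative of $F_A$ at the origin is an equivariant isomorphism. Hence the index over this part is minus the dimension of the centralizer. It is $-1$ if $u\in S^1$. Otherwise $u$ is conjugate to $j$ and the index is $0$. For $k=2$ we have $u=\pm1$, because $\tg^4=1$.

Apply Lemma \ref{lem:local} to the involution $g^2$ of the mapping torus. Its fixed set is the mapping torus of $g$ on $\BB'=\BB^{g^2}$, where the index is $-1+1=0$. So we may replace $\BB$ by $\BB'$. There $g$ is an involution, and hence $[v,t]\mapsto[v,-t]$ is an involution of the mapping torus preserving the section. Its fixed set is a copy of $\BB'$ at $t=0$ and a copy of $\BB^g$ at $t=1/2$. The only part of index zero is the one with $u=j$. By Lemma \ref{lem:local} again, $\beta(g)$ is the Euler number over the space of real configurations with $\phi\neq0$, modulo $\langle j\rangle\cong\ZZ_4$.

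Perturb transversely on this quotient. The real map then has the origin and some number $p$ of free $\langle j\rangle$-orbits as its zeros, and $\beta(g)\equiv p\pmod 2$. After composing with the inverse of its derivative at the origin, the map commutes with $j$. So the local degrees are constant on each orbit, and the total degree is $1+4(\pm1\pm\dots\pm1)$ with $p$ signs. Its absolute value is $d(X)=3$, so $p$ is odd.
\end{proof}

This completes the proof of Theorem \ref{thm:action}.

For a compact smooth $4$-manifold $M$, let $B^f(M)$ be the component of the given structure in the homotopy quotient of $\Lambda(M)$ by $\Homeo_\partial(M)$. It classifies {\it formally smooth} bundles. These are topological $M$-bundles, trivialized near the boundary, with a vector bundle structure on the vertical tangent microbundle. The Alexander trick gives $B^f(D^4)\simeq\Omega^4(\Top(4)/\OO(4))$, and $\mu$ is the forgetful map $B\Diff_\partial(D^4)\to B^f(D^4)$.

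\begin{proof}[Proof of Theorem \ref{thm:morlet}(a)]
Cap one end of $C$ with a linear disk. The result is diffeomorphic to $D^4$ relative to the boundary, and $g=g_0$ near its boundary. Take the mapping torus of $g$ on this disk, and trivialize its boundary using a path from $g_0$ to the identity in $\SO(4)$. This defines a class in $\pi_1B\Diff_\partial(D^4)$.

By Proposition \ref{prop:formal}, the bundle is formally isomorphic, relative to its boundary, to the one built in the same way from $g_0$. The latter is trivial, so the class is in the kernel of $\mu_*$. On the other hand, attaching $S^1\times D^4$ gives the mapping torus of $g$ on $X$, which is nontrivial by Proposition \ref{prop:beta}. So the class is nonzero.
\end{proof}

\section{Borel constructions and higher homotopy groups}

Let $\mathcal{E}_n\to B\ZZ_4=S^\infty/\ZZ_4$ be the smooth $S^4$-bundle associated with the action on $X_n$. The plan is to show that $\mathcal{E}_n$ never has a fiberwise metric of positive scalar curvature, although for suitable $n$ it is linear over any given skeleton.

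\begin{prop}\label{prop:nopsc}
Suppose that the restriction of $\mathcal{E}_n$ to the lens space $B=S^{2N+1}/\ZZ_4$, $N\geq1$, has a fiberwise metric of positive scalar curvature. Then $3^n$ is congruent to a unit of $\ZZ[i]$ modulo $(1-i)^{N+1}$.
\end{prop}

\begin{proof}
Choose an invariant metric on $X_n$. By Proposition \ref{prop:degree} there is an equivariant isomorphism $L$ which differs from the linear part of $F$ by an operator of finite rank. Then $L^{-1}F$ is a compact perturbation of the identity with bounded zero set, and it commutes with $\langle I\rangle\cong\ZZ_4$. It defines an element of the Burnside ring of $\langle I\rangle$. The image of this element in the representation ring $\ZZ[t]/(t^4-1)$ is a virtual permutation representation $\theta$. Its character at $I$ is the degree on real configurations, namely $\pm3^n$.

Forming $S^{2N+1}\times_{\langle I\rangle}(-)$, we obtain a family of such maps over $B$. It defines a class in the stable cohomotopy group $\pi^0(B)$ \cite[Section 2]{BF}, whose image in
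$$K(B)=\ZZ[t]/\bigl(t^4-1,\,(1-t)^{N+1}\bigr)$$
is $\theta$.

A fiberwise metric is an equivariant map from $S^{2N+1}$ to the space of metrics on $X_n$, and it can be joined linearly to the constant one. This deforms the family of maps $F$, with uniformly bounded zero sets. By homotopy lifting, $L$ deforms with it as an isomorphism differing compactly from the linear part. So the class in $\pi^0(B)$ does not change.

If the final metrics have positive scalar curvature, then the linear part of $F$ is invertible and the origin is the only zero of $F$. Rescaling deforms $F$ to its linear part. The class is therefore represented by a family of linear automorphisms, that is, by a map from $B$ to an orthogonal group. Such a map changes the orientation and the $\mathrm{spin}^c$ structure of a trivial bundle, so it multiplies the $K$-theory Thom class by a sign and a line bundle. Every line bundle on $B$ is a power of $t$. Hence $\theta=\pm t^k$ in $K(B)$ for some $k$. Now put $t=i$.
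\end{proof}

Let $\FF(M)$ be the homotopy fiber of $B\Diff_\partial(M)\to B^f(M)$. For $M=S^3\times[0,1]$ or $D^4$, the group $\SO(4)$ acts on $\FF(M)$ preserving the base point. So the linear action $g_0$ gives a bundle over $B\ZZ_4$ with fiber $\FF(M)$ and a base section. Its sections classify smooth $M$-bundles that agree with the linear one near the boundary, together with a formal isomorphism to the linear bundle.

Stacking cylinders makes $\FF(S^3\times[0,1])$ an $H$-space, compatibly with the action of $\SO(4)$. Capping one end gives an equivariant map $\FF(S^3\times[0,1])\to\FF(D^4)$.

\begin{lemma}\label{lem:skeleton}
Let $k\geq1$ and $n=4^{k+1}$. The bundle over $B\ZZ_4$ whose fiber is the stack of $n$ copies of $C$ has a formal isomorphism to the linear bundle for which the resulting section is homotopic to the base section over the $k$-skeleton.
\end{lemma}

\begin{proof}
Put $M=S^3\times[0,1]$. Proposition \ref{prop:formal} gives a section $y_0$ whose underlying smooth bundle has fiber $C$. We first arrange for a power of it to lie in the identity component of $\FF(M)$.

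The group $\pi_0\FF(M)$ is the cokernel of $\pi_1B\Diff_\partial(M)\to\pi_1B^f(M)$. The group $\pi_0\Homeo_\partial(M)$ is generated by the smooth twist along $S^3$ \cite{OP}, so this cokernel is a quotient of $\pi_1\Lambda(M)$. The pair $(M,\partial M)$ has one $1$-cell and one $4$-cell, and $\pi_2(\Top(4)/\OO(4))=0$. So every class in $\pi_1\Lambda(M)$ is represented by a loop supported in a small ball.

Choose such a loop $\omega$ representing the component of $y_0$. Placing $-\omega$ in the four balls of a free orbit gives an invariant loop in $\Lambda(M)$ representing $-4\omega$. Use it to change the formal isomorphism of $y_0^4$. We obtain a section $y$ with values in the identity components, whose smooth bundle is that of $y_0^4$.

Suppose that a section is homotopic to the base section over the $(l-1)$-skeleton, where $l\geq1$. The obstruction over the $l$-skeleton lies in $H^l(\ZZ_4;\pi_l\FF(M))$, and it is additive for the $H$-space structure. This group is killed by $4$. So the fourth power of the section is homotopic to the base section over the $l$-skeleton. By induction, $y^{4^k}$ is as required.
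\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:morlet}(b) and \ref{thm:psc}]
Fix $k\geq1$ and let $n=4^{k+1}$. The exact power of $2$ dividing $3^n-1$ is $2^{2k+4}$. So $3^n$ is not congruent to a unit modulo $(1-i)^{4k+9}$. By Proposition \ref{prop:nopsc}, $\mathcal{E}_n$ has no fiberwise metric of positive scalar curvature over the lens space of dimension $8k+17$. In particular it is not a linear bundle there.

Cap one end of the cylinders in Lemma \ref{lem:skeleton}. This gives a section of the bundle with fiber $\FF(D^4)$ which is homotopic to the base section over the $k$-skeleton. If $\pi_l\FF(D^4)$ vanished for all $k<l\leq8k+17$, the homotopy would extend over the $(8k+17)$-skeleton. Capping the other end, we would find that $\mathcal{E}_n$ is linear there. So one of these groups is nonzero. Since $k$ is arbitrary, Theorem \ref{thm:morlet}(b) follows.

Fiberwise metrics of positive scalar curvature on $\mathcal{E}_n$ are sections of a bundle with fiber $\psc(S^4)$. Over the $k$-skeleton $\mathcal{E}_n$ is linear, so there is a section consisting of round metrics. It does not extend over the $(8k+17)$-skeleton. Hence $\pi_l\psc(S^4)$, based at the round metric, is nonzero for some $l$ with $k\leq l\leq8k+16$. This proves Theorem \ref{thm:psc}.
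\end{proof}

\end{document}
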